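# On the structural stability of families of gradient flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that structurally stable families are not dense among $k$-parameter families of gradient vector fields, for every $k\ge 3$ and on every closed manifold of dimension at least two. Density is known for $k\le 2$, so this determines exactly when Thom's stability question has a positive answer. The obstruction is a flow line joining two saddle-nodes. The Hausdorff limits of nearby flow lines form the straight lines of an affine plane, and every equivalence of families must respect these lines. We construct open sets of three-parameter families with arbitrarily many moduli, and open sets of four-parameter families with infinitely many. The Riemannian metric may be prescribed and held fixed.

## 1. Introduction

Given functions $f_\mu$ and Riemannian metrics $g_\mu$ on a closed manifold $M$, depending smoothly on $k$ parameters, the flows of $-\nabla_{g_\mu}f_\mu$ bifurcate as $\mu$ varies. The family is *structurally stable* if every nearby family has the same flow lines, up to homeomorphisms which depend continuously on $\mu$ and a change of parameters. Are the stable families dense? The question goes back to Thom [Th], whose catastrophe theory takes such families, with $k\le4$, as its basic models. Guckenheimer [Gu] showed that it does not reduce to singularity theory of the functions $f_\mu$.

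The answer is positive for $k=0$ by work of Smale and Palis–Smale [Sm, PS], for $k=1$ by Palis–Takens [PT], and for $k=2$ by Dias Carneiro–Palis [DP]. Takens [Ta2] showed that it is negative for $k\ge8$. To our knowledge the range $3\le k\le 7$, which contains the last two of Thom's cases, has remained open. We show that the answer is negative for all $k\geq 3$.

Our first theorem concerns a *bridge*, which is a flow line running from a saddle-node of index $0$ to a saddle-node of index $1$ along their degenerate directions. Bridges occur persistently in three-parameter families. Those which satisfy some generic conditions are called *regular* (Definition 2.7).

**Theorem 1.1** (Theorem 3.1). *The flow lines which enter a regular bridge carry a real coordinate $\xi$. An equivalence of families which takes one regular bridge to another changes $\xi$ by an affine map.*

The flow lines entering a bridge fill an open set, so separatrices of other critical points can lie among them at no cost in codimension. Any three such separatrices then define a ratio which is a topological invariant of the family. This leads to our main result.

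**Theorem 1.2** (Theorem 4.1). *Let $M$ be a closed manifold of dimension at least two, and let $k\ge3$. There is a non-empty open set of $k$-parameter families of gradients on $M$, none of which is structurally stable. This remains true if the metric is prescribed and only the functions are perturbed.*

**Corollary 1.3.** *On a closed manifold of dimension at least two, the structurally stable families are dense among families of gradients parametrized by the $k$-disk if and only if $k\le2$.*

Our use of the Hausdorff metric and of twisting follows the work of Calle and Liu [CL] on Morse flow categories. They study broken flow lines in the Hausdorff metric without assuming transversality, and they stress that the flow line through a point does not vary continuously with the point. Their counterexample starts from a non-transverse connection, twists the flow inside a small box, and extracts an invariant from the way in which broken lines are approached by unbroken ones. We use these two tools for a family of flows. Here the invariant records *which* broken lines are limits of flow lines along a given sequence of parameters.

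Two other ideas should be credited. The computation that passage through two saddle-nodes is asymptotically affine is due, for planar fields, to Kotova and Stanzo [KS], in their study of the "lips" polycycles. The use of limiting passage maps through a saddle-node to obtain rigidity goes back to Newhouse, Palis and Takens [NPT]. Generic three-parameter families of general vector fields on the sphere are also known to be unstable [IKS]. The examples in [KS] and [IKS] rely on polycycles, which a gradient cannot have. The point of Theorem 1.1 is that no returning orbits are needed.

We use the notion of equivalence of [PT] and [DP], which requires continuity in the parameter. We make no claim about the weaker notion in which this is dropped, or about germs of families at a single degenerate critical point.

### 1.1. Outline

Section 2 contains preliminaries on families of gradients and introduces bridges. In Section 3 we compute the limits of flow lines near a bridge and prove Theorem 1.1. In Section 4 we describe the twisting perturbation and prove Theorem 1.2. Appendix A recalls the normal form that we use.

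## 2. Preliminaries on families of gradients

Throughout, $M$ is a smooth closed manifold of dimension $n\ge2$, and $P$ is a smooth compact manifold of dimension $k$, possibly with boundary.

### 2.1. Families and equivalence

**Definition 2.1.** A *family of gradients* is a smooth family of pairs $(g_\mu,f_\mu)$, $\mu\in P$, of a Riemannian metric and a function on $M$. We denote it by $v$, where $v_\mu=-\nabla_{g_\mu}f_\mu$. The space of families has the $C^\infty$ topology.

**Definition 2.2.** An *equivalence* from $v$ to $\tilde v$ is a homeomorphism
$$H(x,\mu)=(h_\mu(x),\varphi(\mu))$$
of $M\times P$ such that each $h_\mu$ takes the oriented flow lines of $v_\mu$ to those of $\tilde v_{\varphi(\mu)}$. A family is *structurally stable* if it is equivalent to all families in some neighborhood of it.

We measure the failure of stability as follows.

**Definition 2.3.** A family $v$ has *at least $d$ moduli* if it has a continuous deformation $v^t$, with $v^0=v$ and $t$ in a ball about $0$ in some $\mathbb R^D$, with the following property. For every family $w$, the set of $t$ such that $v^t$ is equivalent to $w$ has Hausdorff dimension at most $D-d$.

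### 2.2. Saddle-nodes and bridges

A critical point $q$ of $f$ is a *saddle-node* if the Hessian has a one-dimensional kernel and the third derivative of $f$ along the kernel is non-zero. Its *index* is the number of negative eigenvalues of the Hessian. A flow line which tends to $q$, in forward or backward time, is *central* at $q$ if it does so tangentially to the kernel. We need the following standard consequences of center manifold theory (see [PT, IL]).

- **(a)** If the index is $0$, exactly one flow line leaves $q$. The central flow lines arriving at $q$ fill the interior of the stable set of $q$, which is a non-empty open subset of $M$.
- **(b)** If the index is $1$, the central flow lines arriving at $q$ fill a hypersurface. The unstable set of $q$ is an embedded half-plane, and the central flow lines leaving $q$ fill its interior.
- **(c)** Among nearby gradients which still have a saddle-node near $q$, compact parts of these sets vary continuously. In particular, a compact subset of the open set in (a) stays inside it.

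**Definition 2.4.** A *bridge* $(q,\sigma,q')$ consists of a saddle-node $q$ of index $0$, a saddle-node $q'$ of index $1$, and a flow line $\sigma$ which leaves $q$ and arrives centrally at $q'$. We write $\mathcal E$ for the set of central flow lines arriving at $q$, and $\mathcal F$ for the set of central flow lines leaving $q'$.

**Example 2.5.** Let $g$ be any metric on $M$. Take a short arc, parametrized by arclength $c\in[-3\lambda,3\lambda]$. Extend $c$ to coordinates $(c,z_1,\dots,z_{n-1})$ in which the arc is $\{z=0\}$ and the vectors $\partial_{z_i}$ are orthogonal to it. Set
$$f=V(c)-\tfrac12cz_1^2+\tfrac12\sum_{i\ge2}z_i^2,\qquad V'(c)=-(c^2-\lambda^2)^2 .$$
The arc is invariant, and the flow on it is $\dot c=(c^2-\lambda^2)^2$. Since $V'''(\pm\lambda)\ne0$, the points $q=(-\lambda,0)$ and $q'=(\lambda,0)$ are saddle-nodes, of indices $0$ and $1$. The segment between them is a bridge, and the part of the arc with $c<-\lambda$ lies on a flow line in $\mathcal E$.

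Now let $v$ be a family such that $v_{\mu_0}$ has a bridge, where $\mu_0$ is an interior point of $P$.

**Definition 2.6.** *Normal coordinates* for the bridge are charts $(c,z)$ near $q$ and $(c',z')$ near $q'$, with the properties below. They are defined for $\mu$ in a neighborhood $P_0$ of $\mu_0$, and are $C^3$ jointly in the point and in $\mu$. They identify disjoint boxes $Q$ and $Q'$ with $[-\rho,\rho]\times[-1,1]^{n-1}$.

1. Up to a positive factor, $v_\mu$ is given in the two boxes by
$$\dot c=B(c,\mu),\quad \dot z_i=A_i(c,\mu)z_i\qquad\text{and}\qquad \dot c'=B'(c',\mu),\quad \dot z_i'=A_i'(c',\mu)z_i'.\tag{2.1}$$
2. The functions $B$ and $B'$ have positive second derivative in their first variable, are positive at $\pm\rho$, and attain their minima in $(-\rho,\rho)$.
3. Throughout the boxes, $0>A_1>A_i$ and $A_1'>0>A_i'$ for $i\ge2$.
4. The flow line $\sigma$ meets $Q$ in an initial segment. It meets $Q'$ in a terminal segment, which enters through the interior of the face $c'=-\rho$.

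Normal coordinates exist if the non-zero eigenvalues of $v_{\mu_0}$ at $q$ are linearly independent over $\mathbb Q$, and likewise at $q'$ (Lemma A.2).

Let $\Phi_\mu$ be the map obtained by following the flow from the face $c=\rho$ to the face $c'=-\rho$. It is defined near $z=0$. Let $\Phi^1_\mu$ be its $z_1'$-component, and define the $C^1$ functions
$$\varepsilon(\mu)=\min_cB(c,\mu),\quad \varepsilon'(\mu)=\min_{c'}B'(c',\mu),\quad \delta(\mu)=\Phi^1_\mu(0),\quad \ell(\mu)=\partial_{z_1}\Phi^1_\mu(0).$$
The first three vanish at $\mu_0$. The box $Q$ contains two, one or no critical points according as $\varepsilon$ is negative, zero or positive, and likewise for $Q'$ and $\varepsilon'$.

**Definition 2.7.** The bridge is *regular* if it has normal coordinates in which $\ell(\mu_0)>0$ and $(\varepsilon,\varepsilon',\delta)$ is a submersion at $\mu_0$.

Reversing the sign of $z_1$ reverses that of $\ell$, so the first condition amounts to $\ell(\mu_0)\neq0$. For a regular bridge we shrink $P_0$ so that both conditions hold throughout it. Then
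$$S=\{\mu\in P_0\mid\varepsilon=\varepsilon'=\delta=0\}$$
is a $C^1$ submanifold of dimension $k-3$. Each $\mu\in S$ has a regular bridge, with the same normal coordinates.

The equations (2.1) are linear in $z$ and $z'$, so they make sense for all values of these variables. We call their solutions *extended solutions*. A flow line $\alpha\in\mathcal E$ eventually agrees with a unique extended solution, and we let $\xi(\alpha)$ be the value of $z_1$ on that solution at $c=-\rho$. A flow line $\beta\in\mathcal F$ initially agrees with an extended solution having $z_i'=0$ for $i\geq2$, and we let $\eta(\beta)$ be its value of $z_1'$ at $c'=\rho$. Then
$$\xi\colon\mathcal E\to\mathbb R\ \text{ is surjective},\qquad \eta\colon\mathcal F\to\mathbb R\ \text{ is bijective}.$$

## 3. The rigidity theorem

In this section we prove the following result. Tildes denote the objects attached to the second family.

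**Theorem 3.1.** *Let $v$ and $\tilde v$ have regular bridges at $\mu_0$ and $\tilde\mu_0$. Let $H$ be an equivalence from $v$ to $\tilde v$ with $H(q,\mu_0)=(\tilde q,\tilde\mu_0)$. Then $h=h_{\mu_0}$ maps $\mathcal E$ bijectively to $\tilde{\mathcal E}$, and there are constants $C_1\ne0$ and $C_0$ such that*
$$\tilde\xi(h\alpha)=C_1\,\xi(\alpha)+C_0\qquad\text{for all }\alpha\in\mathcal E.$$

We first attach a relation between $\mathcal E$ and $\mathcal F$ to each sequence of parameters. We then show that these relations are straight lines in the coordinates $(\xi,\eta)$, and deduce the theorem by elementary affine geometry.

### 3.1. Limits of flow lines

Let $\alpha\in\mathcal E$ and $\beta\in\mathcal F$, and choose points $x\in\alpha$ and $x'\in\beta$. The *broken segment* from $x$ to $x'$ is the compact arc which follows $\alpha$ from $x$ to $q$, then $\sigma$ to $q'$, and then $\beta$ to $x'$.

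**Definition 3.2.** Let $\boldsymbol\mu=(\mu_j)$ be a sequence converging to $\mu_0$. The *limit relation* $R(\boldsymbol\mu)\subseteq\mathcal E\times\mathcal F$ consists of the pairs $(\alpha,\beta)$ with the following property. For all large $j$ there is a compact flow segment $\gamma_j$ of $v_{\mu_j}$, running from $x_j$ to $x_j'$, such that $x_j\to x$, $x_j'\to x'$, and $\gamma_j$ converges to the broken segment in the Hausdorff metric.

This does not depend on the choice of $x$ and $x'$. Indeed, we may lengthen or shorten each $\gamma_j$ by a fixed time at either end, and since $f_{\mu_j}$ decreases along $\gamma_j$, the remainder cannot return to a piece which has been removed.

**Lemma 3.3.** *In the situation of Theorem 3.1, $h$ induces bijections $\mathcal E\to\tilde{\mathcal E}$ and $\mathcal F\to\tilde{\mathcal F}$, and*
$$(h\times h)\big(R(\boldsymbol\mu)\big)=\tilde R\big(\varphi(\boldsymbol\mu)\big).$$

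*Proof.* Only one flow line leaves $q$, so $h(\sigma)=\tilde\sigma$ and $h(q')=\tilde q'$. The map $h$ takes the stable set of $q$ to that of $\tilde q$, and hence takes interior to interior. It also takes the unstable half-plane of $q'$ homeomorphically to that of $\tilde q'$, and so preserves their interiors by invariance of domain. By (a) and (b) this gives the two bijections.

Since $M\times P$ is compact, $h_{\mu_j}\to h$ uniformly. Therefore $H$ preserves Hausdorff convergence of flow segments, and so does $H^{-1}$. ∎

### 3.2. Passage through a bridge

Suppose that $\varepsilon(\mu)$ and $\varepsilon'(\mu)$ are positive. Following extended solutions across the first box multiplies $z_i$ by $\Lambda_i$, and following them across the second multiplies $z_1'$ by $\Lambda'$, where
$$\Lambda_i(\mu)=\exp\int_{-\rho}^{\rho}\frac{A_i}{B}\,dc,\qquad \Lambda'(\mu)=\exp\int_{-\rho}^{\rho}\frac{A_1'}{B'}\,dc'.$$
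If $B(\cdot,\mu)$ attains its minimum at $c_\mu$, then $B\le\varepsilon+C(c-c_\mu)^2$. Hence $\int dc/B\to\infty$ as $\varepsilon\to0^+$, and the same holds for $B'$. By Definition 2.6(3), uniformly for $\mu$ near $\mu_0$,
$$\Lambda_1\to0\ \text{ and }\ \Lambda_i/\Lambda_1\to0\ \ (i\ge2)\quad\text{as }\varepsilon\to0^+,\qquad\quad\Lambda'\to\infty\quad\text{as }\varepsilon'\to0^+.\tag{3.1}$$
Define
$$a(\mu)=\ell\,\Lambda_1\Lambda',\qquad b(\mu)=\delta\,\Lambda'.$$

**Lemma 3.4.** *Let $\mu_j\to\mu_0$ with $\varepsilon(\mu_j)>0$ and $\varepsilon'(\mu_j)>0$, and let $Z_j\in\mathbb R^{n-1}$ be bounded. Follow the extended solution from $(-\rho,Z_j)$ to $c=\rho$, apply $\Phi_{\mu_j}$, and follow the extended solution to $c'=\rho$. The final value of $z_1'$ is*
$$Y_j=b(\mu_j)+a(\mu_j)\big(Z_{j,1}+o(1)\big).\tag{3.2}$$

*Proof.* At $c=\rho$ we reach the point $w$ with $w_i=\Lambda_iZ_{j,i}$. By Taylor's formula,
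$$\Phi^1_{\mu_j}(w)=\delta+\ell w_1+O\Big(\sum_{i\ge2}|w_i|\Big)+O(|w|^2).$$
By (3.1), both error terms are $o(\Lambda_1)$. Since $\ell$ is bounded away from zero, multiplying by $\Lambda'$ gives (3.2). ∎

**Lemma 3.5.** *Suppose that $(\alpha,\beta)\in R(\boldsymbol\mu)$. Then $\varepsilon(\mu_j)>0$ and $\varepsilon'(\mu_j)>0$ for large $j$, and (3.2) holds for some sequences with $Z_{j,1}\to\xi(\alpha)$ and $Y_j\to\eta(\beta)$.*

*Consequently, every non-empty limit relation is contained in a set*
$$\{(\alpha,\beta)\mid\kappa_1\xi(\alpha)+\kappa_2\eta(\beta)=\kappa_0\},\qquad(\kappa_1,\kappa_2)\ne(0,0).$$

*Proof.* Choose $x$ and $x'$ so that the parts of the broken segment on $\alpha$ and $\beta$ lie in the interiors of $Q$ and $Q'$. Let $\gamma_j$ be as in Definition 3.2, with $j$ large.

If $\varepsilon(\mu_j)\le0$, then $B$ has a zero to the right of $c(x_j)$, and the flow line through $x_j$ never leaves $Q$. Thus $\varepsilon(\mu_j)>0$. By (3.1), $\gamma_j$ leaves $Q$ close to $\sigma$, and it follows $\sigma$ to the face $c'=-\rho$.

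It could leave $Q'$ only through the faces $|z_1'|=1$ or $c'=\rho$. These are disjoint from the broken segment, so $\gamma_j$ stays in $Q'$ until it reaches $x_j'$. Since $c'(x')>c'(q')$, this forces $\varepsilon'(\mu_j)>0$.

Let $Z_j$ be the value of $z$ at $c=-\rho$ on the extended solution through $x_j$. Let $Y_j$ be the value of $z_1'$ at $c'=\rho$ on the extended solution through $x_j'$. These values are obtained by integrating over intervals on which $B$ and $B'$ are bounded away from zero. Hence $Z_j$ converges, $Z_{j,1}\to\xi(\alpha)$, and $Y_j\to\eta(\beta)$. They satisfy (3.2) by Lemma 3.4.

For the last claim, divide (3.2) by $1+|a(\mu_j)|+|b(\mu_j)|$, and pass to a subsequence on which the three normalized coefficients converge. The subsequence depends only on $\boldsymbol\mu$. We obtain a non-trivial equation $\kappa_1\xi+\kappa_2\eta=\kappa_0$ which holds on all of $R(\boldsymbol\mu)$. It has a solution, so $(\kappa_1,\kappa_2)\ne(0,0)$. ∎

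The next lemma is where three parameters are needed.

**Lemma 3.6.** *For all $a_0>0$ and $b_0\in\mathbb R$, there is a sequence $\boldsymbol\mu$ such that*
$$R(\boldsymbol\mu)=\{(\alpha,\beta)\mid\eta(\beta)=a_0\xi(\alpha)+b_0\}.$$

*Proof.* Complete $(\varepsilon,\varepsilon',\delta)$ to $C^1$ coordinates centered at $\mu_0$, and set the other coordinates equal to zero. Fix a small $r>0$ and consider the rectangle $0\le\varepsilon\le r$, $|\delta|\le r$. By (3.1) we can fix $\varepsilon'\in(0,r)$ so small that $r\Lambda'>|b_0|$ on the whole rectangle, and $a>a_0$ on the side $\varepsilon=r$.

Also by (3.1), the function $a$ extends continuously by zero to the side $\varepsilon=0$. So $a-a_0$ has opposite signs on the sides $\varepsilon=0$ and $\varepsilon=r$, while $b-b_0$ has opposite signs on the sides $\delta=\pm r$. By the Poincaré–Miranda theorem they have a common zero, at which necessarily $\varepsilon>0$. Letting $r\to0$, we obtain $\mu_j\to\mu_0$ with $a(\mu_j)=a_0$ and $b(\mu_j)=b_0$.

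Lemma 3.5 shows that $R(\boldsymbol\mu)$ is contained in the stated set. Conversely, suppose that $\eta(\beta)=a_0\xi(\alpha)+b_0$. Choose $x$ and $x'$ as in the previous proof, and consider the flow line of $v_{\mu_j}$ through $x$. It follows $\alpha$ into an arbitrarily small neighborhood of $q$. Since $|z|$ decreases, it then follows the axis $z=0$ out of $Q$, and continues along $\sigma$ into $Q'$. By Lemma 3.4, its extended solution has $Y_j\to\eta(\beta)$.

In $Q'$, the quantity $|z_1'|$ increases, and the other $|z_i'|$ decrease. The flow line therefore stays in $Q'$ until $c'=c'(x')$, where it reaches a point $x_j'\to x'$. Forward from its entry into $Q'$ it follows $\sigma$, and backward from $x_j'$ it follows $\beta$, in both cases into an arbitrarily small neighborhood of $q'$. Between these two times it stays near $q'$, because each of $c'$ and $|z_i'|$ is monotone. Thus $(\alpha,\beta)\in R(\boldsymbol\mu)$. ∎

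### 3.3. Proof of Theorem 3.1

Let $\psi=\tilde\eta\circ h\circ\eta^{-1}$, which is a bijection of $\mathbb R$ by Lemma 3.3. Fix $a>0$ and $b\in\mathbb R$. By Lemma 3.6, the set $\{\eta=a\xi+b\}$ is a limit relation, and it projects onto both $\mathcal E$ and $\mathcal F$.

By Lemma 3.3, its image under $h\times h$ is a limit relation of $\tilde v$ which projects onto both $\tilde{\mathcal E}$ and $\tilde{\mathcal F}$. By Lemma 3.5, this image satisfies an equation $\kappa_1\tilde\xi+\kappa_2\tilde\eta=\kappa_0$. Neither $\kappa_1$ nor $\kappa_2$ can vanish, since neither $\tilde\eta$ nor $\tilde\xi$ is constant. Hence there are $a'\ne0$ and $b'$, depending on $a$ and $b$, such that
$$\psi\big(a\xi(\alpha)+b\big)=a'\,\tilde\xi(h\alpha)+b'\qquad\text{for all }\alpha\in\mathcal E.\tag{3.3}$$

Taking $(a,b)=(1,0)$ shows that $\tilde\xi\circ h$ is a non-constant affine function of $\psi\circ\xi$. It therefore suffices to prove that $\psi$ is affine. Substituting back into (3.3), and using that $\xi$ is surjective, we get
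$$\psi(ax+b)=a''\psi(x)+b''\qquad\text{for all }x\in\mathbb R,\tag{3.4}$$
where $a''$ and $b''$ depend on $a$ and $b$. Composing $\psi$ with an affine map, we may assume that $\psi(0)=0$ and $\psi(1)=1$.

If $a=1$ and $b\ne0$, then $x\mapsto x+b$ has no fixed point. Neither does its conjugate $y\mapsto a''y+b''$, so $a''=1$. Setting $x=0$ in (3.4) gives $b''=\psi(b)$, and hence $\psi$ is additive.

If $b=0$, then setting $x=0$ and $x=1$ gives $\psi(ax)=\psi(a)\psi(x)$. In particular $\psi(a^2)=\psi(a)^2\ge0$. So $\psi$ is additive and non-decreasing, with $\psi(1)=1$, and it is therefore the identity. ∎

## 4. A counterexample to generic stability

We now use Theorem 3.1 to prove the main result.

**Theorem 4.1.** *Let $k\ge3$ and $d\ge1$, and let $g$ be a Riemannian metric on $M$. There is an open set $\mathcal U$ of families of gradients with the following properties.*

1. *It contains families with $g_\mu=g$ for all $\mu$.*
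2. *Every family in $\mathcal U$ can be approximated by families with at least $d$ moduli. Both the approximation and the deformation exhibiting the moduli change only the functions $f_\mu$.*
3. *No family in $\mathcal U$ is structurally stable, even under perturbations of the functions alone.*

*If $k\ge4$, then $\mathcal U$ and the approximating families can be chosen independently of $d$.*

### 4.1. A perturbation of the flow lines

Calle and Liu [CL, §4.1] displace flow lines inside a box by changing the metric. We only need to displace one flow line at a time, and this can be done by changing the function instead.

**Lemma 4.2.** *Let $\gamma$ be a non-constant compact flow segment of $-\nabla_gf$, which ends at a point $y_0$ of a level set $L$. Let $U$ be a neighborhood of an interior point of $\gamma$. For $y\in L$ near $y_0$ there are smooth functions $u_y$ supported in $U$, depending smoothly on $y$ and with $u_{y_0}=0$, such that the flow line of $-\nabla_g(f+u_y)$ through the initial point of $\gamma$ passes through $y$.*

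*Proof.* Choose flow box coordinates $(\tau,w)$ around $\gamma$, where $\tau=f$, the coordinate $w$ is constant along flow lines, and $\gamma=\{w=0\}$. Let $\gamma_y(\tau)=(\tau,\chi_1(\tau)w(y))$. Here $\chi_1$ changes from $0$ to $1$ as $\tau$ decreases across a short interval over which $\gamma$ lies in $U$.

Let $\nu$ be the component of $\nabla_gf$ normal to $\gamma_y$. It vanishes outside that interval. For $p\in\gamma_y$ and a small vector $X$ normal to $\gamma_y$ at $p$, put
$$u_y(\exp_pX)=-\chi_2(|X|)\,\langle\nu(p),X\rangle,$$
where $\chi_2$ is a fixed cutoff of small support which equals $1$ near $0$. Along $\gamma_y$, the gradient of $f+u_y$ is the tangential component of $\nabla_gf$. This is non-zero, so $\gamma_y$ is a flow line. ∎

We refer to this operation as *twisting* $\gamma$.

Suppose that $(q,\sigma,q')$ is a bridge and that $L$ is a level set crossing $\sigma$. The central flow lines arriving at $q'$ meet $L$ in a hypersurface of $L$. Choose a path $y(s)$ in $L$ which crosses this hypersurface transversally at $y(0)=\sigma\cap L$, and twist $\sigma$ above $L$. We obtain functions $u_{y(s)}$, which we call a *splitting* of the bridge. For the gradient of $f+u_{y(s)}$, the flow line leaving $q$ passes on one side of the hypersurface when $s>0$, and on the other side when $s<0$.

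### 4.2. An open set of families

**Definition 4.3.** An *$m$-marking* of a bridge consists of distinct non-degenerate critical points $p_0,\dots,p_{m+1}$ of index $1$, together with flow lines $\alpha_i\in\mathcal E$ such that $\alpha_i$ leaves $p_i$.

**Construction 4.4.** Start with the function of Example 2.5, for the given metric $g$. Near the point $(-2\lambda,0)$, choose $m+2$ disjoint flow boxes. We take them to lie between the same two level sets, and inside the open set filled by $\mathcal E$.

Modify $f$ in the interior of each box so as to create exactly two non-degenerate critical points, of indices $1$ and $2$, with the first at the lower level [Mi, Lemma 8.2]. Let $p_i$ be the new point of index $1$ in the $i$th box. A flow line $\alpha_i$ leaving $p_i$ cannot converge inside the box, so it exits through the bottom. It then follows the unchanged flow and arrives centrally at $q$. This gives an $m$-marked bridge.

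Choose coordinates $(\mu_1,\dots,\mu_k)$ centered at an interior point of $P$, and for small $\mu$ set
$$f_\mu=f+\mu_1\chi c+\mu_2\chi'c+u_{y(\mu_3)}.$$
Here $\chi$ and $\chi'$ are bump functions of small support, equal to $1$ near $q$ and $q'$ respectively, and $u_{y(s)}$ is a splitting of the bridge. Extend $f_\mu$ to a smooth function on $M\times P$, and take $g_\mu=g$.

**Lemma 4.5.** *The family of Construction 4.4 has an open neighborhood $\mathcal U_m$ in which every family has an $m$-marked bridge at some interior point of $P$.*

*Proof.* We work in the slice $\mu_4=\dots=\mu_k=0$. In the given family, the saddle-node $q$ persists exactly when $\mu_1=0$, and it is unfolded transversally by $\mu_1$. The same holds for $q'$ and $\mu_2$.

Fix a small $s_0>0$. By the implicit function theorem, every sufficiently close family has both saddle-nodes along an arc of parameters close to the segment $\{\mu_1=\mu_2=0,\ |\mu_3|\le s_0\}$. By (c), the flow line leaving $q$ passes on opposite sides of the stable hypersurface of $q'$ at the two ends of this arc. So there is a bridge at some intermediate parameter.

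The points $p_i$ persist, and compact parts of their unstable flow lines vary continuously. By (c), these flow lines remain in $\mathcal E$. ∎

For a marked bridge, we choose the normal coordinates so that each $\alpha_i$ enters $Q$ through the interior of the face $c=-\rho$ (Lemma A.2). For $\mu$ near $\mu_0$, let $\xi_i(\mu)$ be the $z_1$-coordinate at which the continuation of $\alpha_i$ crosses this face. This is a $C^1$ function of $\mu$, and for $\mu\in S$ it equals $\xi(\alpha_i)$.

**Lemma 4.6.** *Every family in $\mathcal U_m$ can be approximated, by changing only the functions, by a family which has a regular $m$-marked bridge with $\xi_0\ne\xi_1$.*

*Proof.* Let $\mu_0$ be a parameter given by Lemma 4.5. We make five arbitrarily small perturbations. The marking survives each of them.

**Step 1.** Near $q$ and near $q'$, add small quadratic functions which are diagonal in an eigenbasis and vanish on the kernel. The two points remain saddle-nodes of $v_{\mu_0}$, and we can make the non-zero eigenvalues at each of them linearly independent over $\mathbb Q$.

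This may break the bridge. To restore it, fix a splitting and a small $s_0>0$ beforehand. If the quadratic functions are small enough, then by (c) and the intermediate value theorem, adding $u_{y(s)}$ for some $|s|<s_0$ gives a bridge again. Normal coordinates now exist.

**Step 2.** Let $e$ span the kernel of the Hessian at $q$. The differential of $\varepsilon$ at $\mu_0$ is a non-zero multiple of the differential of $\mu\mapsto(df_\mu)_q(e)$, and similarly for $\varepsilon'$. We can therefore make $d\varepsilon$ and $d\varepsilon'$ independent by adding small terms which, near $\mu_0$, are linear in $\mu-\mu_0$. This does not change $v_{\mu_0}$.

We now fix normal coordinates. The remaining perturbations are supported away from $Q$ and $Q'$, so they do not affect these coordinates.

**Step 3.** We arrange that $\ell(\mu_0)\ne0$. Transport the vector $\partial_{z_1}$ forward along $\sigma$ by the linearized flow. Transport backward the covector which equals $dz_1'$ on the face $c'=-\rho$ and annihilates the flow direction. Using the metric, we regard the results as nowhere vanishing sections $e_1(t)$ and $e_2(t)$ of the normal bundle of $\sigma$. Their inner product is $\ell(\mu_0)$.

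Add $su$ to the functions, where $u$ is supported near a point of $\sigma$ between the boxes, and where $u$ and $du$ vanish along $\sigma$. Then $\sigma$ remains a flow line. By variation of constants,
$$\frac{d\ell}{ds}\Big|_{s=0}=-\int\operatorname{Hess}u\,\big(e_1(t),e_2(t)\big)\,dt.$$
The Hessian of $u$ in the normal directions can be any symmetric form, so we can make this integral non-zero. Then $\ell(\mu_0)\ne0$ for small $s\ne0$.

**Step 4.** Add a splitting $u_{y(s(\mu))}$, where $s(\mu)$ is small and, near $\mu_0$, is linear in $\mu-\mu_0$. This does not change $v_{\mu_0}$, and it changes $d\delta$ by a non-zero multiple of $ds$. Since $k\ge3$, we can make $d\varepsilon$, $d\varepsilon'$ and $d\delta$ independent.

**Step 5.** If $\xi_0(\mu_0)=\xi_1(\mu_0)$, twist $\alpha_1$ by Lemma 4.2 to separate these two values. ∎

### 4.3. The moduli

Let $v$ be a family as in the conclusion of Lemma 4.6. After shrinking $P_0$, we may define a $C^1$ map
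$$I\colon S\to\mathbb R^m,\qquad I=\left(\frac{\xi_2-\xi_0}{\xi_1-\xi_0},\ \dots,\ \frac{\xi_{m+1}-\xi_0}{\xi_1-\xi_0}\right).$$
By Theorem 3.1, the value of $I$ is preserved by any equivalence which matches two marked regular bridges and their markings.

**Proposition 4.7.** *Suppose that $m>k-3$ and that $S$ contains $N$ distinct points. Then $v$ has at least $N(m-k+3)$ moduli, and they are exhibited by a deformation of the functions alone.*

*Proof.* Let $\mu^1,\dots,\mu^N$ be the given points. For $1\le l\le N$ and $2\le i\le m+1$, twist the flow line $\alpha_i$ of $v_{\mu^l}$ by a real parameter $t_{l,i}$, in a direction which changes $\xi_i(\mu^l)$ with non-zero derivative. We take the support to be disjoint from $Q$, $Q'$, $\sigma$, the points $p_0,\dots,p_{m+1}$, and the other marked flow lines. We multiply the twisting function by a bump function of $\mu$ which equals $1$ at $\mu^l$, with supports small and disjoint for different $l$.

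This gives a deformation $v^t$, for $t$ in a small ball $T\subseteq\mathbb R^{Nm}$. All the families $v^t$ have the same normal coordinates and the same set $S$. Let $I^t\colon S\to\mathbb R^m$ be the map defined by $v^t$. After shrinking $T$, the map
$$J(t)=\big(I^t(\mu^1),\dots,I^t(\mu^N)\big)$$
is a $C^1$ diffeomorphism onto its image.

*Claim.* There is $\theta>0$ with the following property. If $s,t\in T$ and some equivalence from $v^t$ to $v^s$ moves every point of $M\times P$ by less than $\theta$, then $J(t)\in I^s(S)^N$.

To prove the claim, let $(h_\mu,\varphi)$ be such an equivalence. Fix $l$, and put $h=h_{\mu^l}$ and $\tilde\mu=\varphi(\mu^l)$. For small $\theta$, the parameter $\tilde\mu$ lies in $P_0$ and is close to $\mu^l$.

The map $h$ is a bijection on critical points, and $v^t_{\mu^l}$ has exactly one critical point in each of $Q$ and $Q'$. So the same is true of $v^s_{\tilde\mu}$, which means that $\varepsilon(\tilde\mu)=\varepsilon'(\tilde\mu)=0$.

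The flow line $h(\sigma)$ leaves the saddle-node in $Q$, so it enters $Q'$ with $z_1'=\delta(\tilde\mu)$. If this value were non-zero, then $h(\sigma)$ would reach the face $|z_1'|=1$. This is impossible, as it stays within $\theta$ of $\sigma$. Hence $\tilde\mu\in S$.

Finally, $h(p_i)$ is the continuation of $p_i$. A fixed short initial segment of $\alpha_i$ is taken by $h$ to a nearby initial segment of one of the two flow lines leaving $h(p_i)$. So $h(\alpha_i)$ is the continuation of $\alpha_i$.

These arguments involve only regions in which $v^t$ and $v^s$ agree with $v$, so $\theta$ does not depend on $s$ or $t$. Theorem 3.1 now gives $I^t(\mu^l)=I^s(\tilde\mu)$, which proves the claim.

Now let $w$ be any family, and let $T_w$ be the set of $t\in T$ such that $v^t$ is equivalent to $w$. For each $t\in T_w$, choose an equivalence $H_t$ from $v^t$ to $w$. For $s\in T_w$, consider the set of continuous self-maps $H$ of $M\times P$ such that $H_s^{-1}H$ moves every point by less than $\theta$. This set is an open neighborhood of $H_s$ in the uniform topology.

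That topology is separable and metrizable. So countably many of these neighborhoods, say those of $H_{s_1},H_{s_2},\dots$, contain every $H_t$. Applying the claim to the equivalences $H_{s_i}^{-1}H_t$, we obtain
$$J(T_w)\subseteq\bigcup_iI^{s_i}(S)^N.$$
The right side is a countable union of $C^1$ images of the manifold $S^N$, which has dimension $N(k-3)$. Therefore $T_w$ has Hausdorff dimension at most $N(k-3)=Nm-N(m-k+3)$. ∎

*Proof of Theorem 4.1.* If $k=3$, take $m=d$ and $N=1$. If $k\ge4$, take $m=k-2$ and $N=d$, which is possible because $S$ then has positive dimension. In either case let $\mathcal U=\mathcal U_m$.

Part (1) holds by Construction 4.4. Part (2) follows from Lemma 4.6 and Proposition 4.7. When $k\geq 4$, neither $m$ nor the approximating family depends on $d$.

For part (3), suppose that $w\in\mathcal U$ is equivalent to every sufficiently close family with the same metrics. Choose an approximating family $v$ as in (2), close enough to $w$. Then $v^t$ is equivalent to $w$ for all $t$ near $0$. So $T_w$ contains an open ball, which contradicts Proposition 4.7. ∎

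Theorem 1.2 follows. Corollary 1.3 follows by combining it with [Sm, PS], [PT] and [DP].

## Appendix A. Background on normal forms

We use Takens's linearization theorem for partially hyperbolic rest points [Ta1], in the form with parameters given in [IY] and [IL]. The following special case is enough.

**Theorem A.1.** *Let $v_\mu$ be a smooth family of vector fields, and let $q$ be a zero of $v_{\mu_0}$. Suppose that the linearization at $q$ has a simple zero eigenvalue, and that its other eigenvalues are real and linearly independent over $\mathbb Q$. For every finite $r$ there is a family of charts $(c,z)$, of class $C^r$ jointly in the point and in $\mu$ near $(q,\mu_0)$, in which $v_\mu$ is a positive multiple of*
$$\dot c=B(c,\mu),\qquad\dot z=A(c,\mu)z.$$
*Here $c\in\mathbb R$, $z\in\mathbb R^{n-1}$, and $A(c,\mu)$ is a matrix.*

**Lemma A.2.** *Suppose that $v_{\mu_0}$ has a bridge, and that the non-zero eigenvalues at each of $q$ and $q'$ are linearly independent over $\mathbb Q$. Then the bridge has normal coordinates. They can be chosen so that finitely many given flow lines in $\mathcal E$ enter $Q$ through the interior of the face $c=-\rho$.*

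*Proof.* Apply Theorem A.1 at $q$ with $r$ large, centering the chart at $q$. The matrix $A(0,\mu_0)$ has distinct real eigenvalues. Consider the induced flow on triples $(c,\mu,[z])$, where $[z]\in\mathbb{RP}^{n-2}$ and $\dot\mu=0$.

Each eigenline gives a rest point of this flow at which the projective directions are hyperbolic. A local center manifold there is the graph of a map $(c,\mu)\mapsto[z]$, and so defines an invariant line field. In a frame spanning these $n-1$ line fields, the equation for $z$ is diagonal. For $r$ large, the resulting chart is $C^3$. We do the same at $q'$.

Since $q$ and $q'$ are saddle-nodes, $B(\cdot,\mu_0)$ and $B'(\cdot,\mu_0)$ have non-degenerate double zeros at the origin. After possibly reversing $c$ and $c'$, these are minima. Order the coordinates so that $A_1$ is the eigenvalue at $q$ closest to zero among the negative ones, and $A_1'$ is the positive eigenvalue at $q'$. Conditions (1)–(3) of Definition 2.6 then hold on small boxes, for $\mu$ close to $\mu_0$.

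Choose the boxes inside disjoint neighborhoods of $q$ and $q'$ which meet $\sigma$ only in an initial and a terminal segment. Along $\sigma$ we have $c'\to0^-$ and $z'\to0$. Along the given flow lines in $\mathcal E$ we have $c\to0^-$ and $z\to0$. So we may first fix the size of the boxes in the $z$ and $z'$ directions, and then take $\rho$ so small that these flow lines enter through the interiors of the required faces. Rescaling $z$ and $z'$ completes the proof. ∎

## References

[CL] M. E. Calle and F. Liu, *On the classifying space of a Morse flow category*, arXiv:2603.23695 (2026).

[DP] M. J. Dias Carneiro and J. Palis, *Bifurcations and global stability of families of gradients*, Publ. Math. IHÉS 70 (1989), 103–168.

[Gu] J. Guckenheimer, *Bifurcation and catastrophe*, in Dynamical Systems (Salvador, 1971), Academic Press, 1973, 95–109.

[IKS] Yu. Ilyashenko, Yu. Kudryashov and I. Schurov, *Global bifurcations in the two-sphere: a new perspective*, Invent. Math. 213 (2018), 461–506.

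[IL] Yu. Ilyashenko and W. Li, *Nonlocal Bifurcations*, Math. Surveys Monogr. 66, Amer. Math. Soc., 1999.

[IY] Yu. Ilyashenko and S. Yakovenko, *Finitely-smooth normal forms of local families of diffeomorphisms and vector fields*, Russian Math. Surveys 46 (1991), no. 1, 1–43.

[KS] A. Kotova and V. Stanzo, *On few-parameter generic families of vector fields on the two-dimensional sphere*, in Concerning the Hilbert 16th Problem, Amer. Math. Soc. Transl. Ser. 2, 165 (1995), 155–201.

[Mi] J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton Univ. Press, 1965.

[NPT] S. Newhouse, J. Palis and F. Takens, *Bifurcations and stability of families of diffeomorphisms*, Publ. Math. IHÉS 57 (1983), 5–71.

[PS] J. Palis and S. Smale, *Structural stability theorems*, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 223–231.

[PT] J. Palis and F. Takens, *Stability of parametrized families of gradient vector fields*, Ann. of Math. 118 (1983), 383–421.

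[Sm] S. Smale, *On gradient dynamical systems*, Ann. of Math. 74 (1961), 199–206.

[Ta1] F. Takens, *Partially hyperbolic fixed points*, Topology 10 (1971), 133–147.

[Ta2] F. Takens, *Moduli of stability for gradients*, in Singularities and Dynamical Systems (Iráklion, 1983), North-Holland Math. Stud. 103, 1985, 69–79.

[Th] R. Thom, *Stabilité structurelle et morphogénèse*, Benjamin, 1972.
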